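\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\eps}{\epsilon}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Scal}{\operatorname{Scal}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dvg}{\operatorname{div}}
\newcommand{\dv}{\operatorname{dv}}
\newcommand{\ov}{\mathrm{ov}}

\begin{document}

\title[Complex hyperbolic Dehn filling and definite Einstein $4$--manifolds]{Taub--NUT bubbles, complex hyperbolic Dehn filling and definite Einstein $4$--manifolds}
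\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct Einstein metrics on smooth $4$--manifolds homeomorphic to $\CP\#\CP\#\CP$. The only simply connected Einstein $4$--manifolds with definite intersection form known so far were $S^4$ and $\CP$, and $b_2=3$ is the largest value allowed by the Hitchin--Thorpe inequality. We find infinitely many such metrics. They have negative scalar curvature and holonomy $SO(4)$.

The metrics come from a Dehn filling theorem for complex hyperbolic surfaces. A cusp of degree one is closed by a neighbourhood of a nodal elliptic curve, with its orientation reversed. The geometry of the filling interpolates between the Ooguri--Vafa metric and the cusp, and it contains a single Taub--NUT bubble. The definite manifolds are obtained by filling the four cusps of a ball quotient found by Hirzebruch.
\end{abstract}

\maketitle

\section{Introduction}

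In 1974 Hitchin \cite{Hitchin} proved that a closed oriented Einstein $4$--manifold satisfies $2\chi\geq 3|\sign|$, an inequality also found by Thorpe, and he determined when equality holds. One consequence is that the connected sum $\#_k\CP$ has no Einstein metric for $k\geq 4$. By the theorems of Donaldson \cite{Donaldson:definite} and Freedman \cite{Freedman}, every smooth closed simply connected $4$--manifold with definite intersection form is homeomorphic to some $\#_k\CP$. Definite simply connected Einstein $4$--manifolds therefore fall into at most four homeomorphism types. Two of these are $S^4$ and $\CP$. As far as we know, the cases $k=2,3$ have been open ever since.

The usual sources of Einstein metrics do not reach these two cases. No such manifold carries a K\"ahler--Einstein metric, because of the Miyaoka--Yau inequality. Gursky--LeBrun \cite{Gursky:LeBrun} excluded Einstein metrics of non-negative sectional curvature. Ozuch \cite{Ozuch}, Li--Sun \cite{Li:Sun}, Broder--Lafuente \cite{Broder:Lafuente} and Chu--Stern \cite{Chu:Stern} have recently produced toric Einstein metrics on infinitely many simply connected $4$--manifolds. However, a simply connected toric Einstein $4$--manifold satisfies $\chi\geq 3|\sign|$ \cite{Li:Sun}, and this fails for $k=2,3$. In this paper we settle the case $k=3$.

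\begin{theorem}\label{thm:Main}
There are infinitely many pairwise non-homothetic Einstein $4$--manifolds homeomorphic to $\CP\#\CP\#\CP$. They have negative scalar curvature and holonomy $SO(4)$.
\end{theorem}

Theorem \ref{thm:Definite} below is a more detailed version. We have not determined the diffeomorphism type of these manifolds. Thus either the standard $\#_3\CP$ carries infinitely many Einstein metrics, or it has an exotic smooth structure which carries one. The case $k=2$ remains open.

Our examples are Dehn fillings. Anderson \cite{Anderson} and Bamler \cite{Bamler} showed that the toral cusps of a real hyperbolic manifold can be closed by copies of $D^2\times T^{n-2}$, along long slopes, so that the result is Einstein. A complex hyperbolic cusp in real dimension $4$ has as cross-section a circle bundle over a $2$--torus $\T$. The obvious filling is the associated disc bundle. It depends on no parameter, and Di Cerbo--Golla \cite{DiCerbo:Golla} showed that the analogue of Anderson's theorem fails for it.

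We use a different filling. Say that the cusp has \emph{degree one} if the circle bundle has Euler number $\pm1$. The cross-section then also bounds a neighbourhood $N$ of a nodal fibre in an elliptic surface. It does so in infinitely many ways, one for each \emph{slope}, that is, for each primitive class $\gamma\in H_1(\T;\Z)$ up to sign. In the filling both $\gamma$ and the circle fibre become contractible. The complex orientations of $N$ and of the cusp are opposite. We write $|\gamma|$ for the length of $\gamma$ in the flat torus $\T$.

\begin{theorem}\label{thm:Filling}
Let $X$ be a complete complex hyperbolic surface of finite volume whose cusps have degree one, and let $K\geq1$. Choose a slope $\gamma_j$ at each cusp, with $|\gamma_i|\leq K|\gamma_j|$ for all $i,j$. If the slopes are long enough, then the closed $4$--manifold obtained by filling the cusps with copies of $N$ along the $\gamma_j$ has an Einstein metric of negative scalar curvature.
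\end{theorem}

The geometry of these metrics is described in Theorem \ref{thm:Filling:precise}. Hirzebruch \cite{Hirzebruch} found a complex hyperbolic surface with $\chi=1$ and four cusps of degree one. Its fillings have $\chi=5$ and signature $3$, and suitable long slopes kill the fundamental group.

The starting point for the construction is Foscolo's work \cite{Foscolo} on collapsing K3 surfaces. There a Gibbons--Hawking metric with short circle fibres serves as a background, ALF gravitational instantons appear as bubbles, and one deforms a triple of $2$--forms instead of a metric. All three features are present here. The centre of $N$ carries the Ooguri--Vafa metric \cite{Ooguri:Vafa}, which Gross--Wilson \cite{Gross:Wilson} used for the singular fibres of elliptic K3 surfaces. It is a Gibbons--Hawking metric whose centres form a periodic chain, and it contains one Taub--NUT bubble. We take its quotient by a screw motion determined by the slope.

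The Ooguri--Vafa metric is incomplete: its harmonic function changes sign at a finite distance from the chain. Our main observation is that a negative Einstein constant of the right size repairs this. There is an Einstein metric, invariant under the Heisenberg group, which starts like the Ooguri--Vafa metric and ends like the complex hyperbolic plane. It is not explicit, and we find it by a shooting argument. Fu--Hein--Jiang \cite{Fu:Hein:Jiang} have closed the same cusps in a different way, with Tian--Yau spaces. Their metrics are K\"ahler and arise from smoothings of surface singularities.

The analysis rests on a sign. In the orientation of $N$, the self-dual block of the curvature operator of our model is negative semi-definite. That such a sign controls the linearised Einstein equation is known from Biquard--Rollin \cite{Biquard:Rollin} and Fine--Krasnov--Singer \cite{FKS}. The anti-self-dual curvature is unbounded, so we use a first order form of the equations in which it does not appear. This is a gauge-fixed version of Pleba\'nski's formulation \cite{Plebanski}, and it extends the use of definite triples in \cite{Donaldson:2:forms,Foscolo}. An $L^2$--estimate is then enough to solve the non-linear problem.

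\subsection*{Plan of the paper}
Section \ref{sec:Triples} rewrites the Einstein equation in terms of a triple of $2$--forms and a connection. The two building blocks are described in Sections \ref{sec:OV} and \ref{sec:Heisenberg}. They are glued to the cusps in Section \ref{sec:Approximate}, and in Section \ref{sec:Perturbation} we perturb the result to an Einstein metric. Theorem \ref{thm:Main} is proved in Section \ref{sec:Definite}.

\section{Triples, connections and Einstein metrics on $4$--manifolds}\label{sec:Triples}

Let $M$ be an oriented $4$--manifold and $E\to M$ an oriented Euclidean vector bundle of rank $3$. In an oriented orthonormal frame an $E$--valued form is a triple of forms. With $(i,j,k)$ a cyclic permutation of $(1,2,3)$, put $(a\times b)_i=a_j\wedge b_k-a_k\wedge b_j$. A metric connection on $E$ is locally a triple $A$ of $1$--forms, with
\[
d_A=d+A\times,\qquad F_A=dA+\tfrac12A\times A .
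\]

\begin{definition}
An $E$--valued $2$--form $\omega$ is an \emph{orthonormal triple} if locally $\omega_i=e^0\wedge e^i+e^j\wedge e^k$ for an oriented coframe $e^0,\dots,e^3$. The associated metric $g_\omega$ is the one for which this coframe is orthonormal.
\end{definition}

An orthonormal triple identifies $E$ with $\Lambda^+$. Any nearby triple such that $\omega_i\wedge\omega_j=2\delta_{ij}\dv$ for a volume form $\dv$ is again orthonormal. For a $1$--form $Y$ set $J_iY=\ast(Y\wedge\omega_i)=Y^\sharp\lrcorner\,\omega_i$, so that $J_i^2=-1$ and $J_1J_2=J_3$. We write $JY$ for the resulting triple, and $J\cdot a=\sum_iJ_ia_i$ for a triple $a$ of $1$--forms. Then
\begin{equation}\label{eq:Cross}
\ast(a\times\omega)=a+J(J\cdot a),\qquad J\cdot JY=-3Y .
\end{equation}
It follows that $a\mapsto a\times\omega$ is an isomorphism. Hence there is a unique metric connection with $d_A\omega=0$, namely the Levi--Civita connection of $\Lambda^+$.

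We split an $E$--valued $2$--form as $G=G^+\omega+G^-$, with $G^+\in\operatorname{End}E$ and $G^-$ anti-self-dual, and we set $\tr G=\tr G^+$. For an endomorphism $P$ of $TM$ write $P\cdot\omega=\omega(P\,\cdot,\cdot)+\omega(\cdot,P\,\cdot)$. The curvature of the Levi--Civita connection is given by
\begin{equation}\label{eq:Curvature}
F_A^+=-W^+-\tfrac1{12}\Scal,\qquad F_A^-=-\tfrac12\Ric_0\cdot\,\omega ,
\end{equation}
where $\Ric_0$ is the trace-free Ricci tensor. Thus $\Ric=-6g_\omega$ if and only if $F_A=\Psi\omega$ with $\tr\Psi=6$.

\subsection{The deformation problem}

Suppose we are given an orthonormal triple $\omega$, a metric connection $A$ and a symmetric endomorphism $\Psi$ of $E$ with $\tr\Psi=6$. The failure of these data to define an Einstein metric is measured by
\begin{equation}\label{eq:Errors}
Z_1=d_A\omega,\qquad Z_2=F_A-\Psi\omega .
\end{equation}
Undecorated operations refer to $g_\omega$. Our unknowns are a small anti-self-dual $E$--valued $2$--form $\eta$, a function $u$ and an $E$--valued $1$--form $b$. Put
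\[
S=\bigl(\mathrm{id}+\tfrac12\langle\eta_i,\eta_j\rangle\bigr)^{1/2},\qquad \omega_\eta=S\omega+\eta .
\]
Then $\omega_\eta$ is an orthonormal triple with the same volume form as $\omega$. A subscript $\eta$ refers to this triple, and in the rest of this section so does $J$. Define $a$ and $G$ by
\[
a+J(J\cdot a)=b-J\,du,\qquad G=F_A+d_Ab+a\times b-\tfrac12a\times a .
\]
The equations we shall solve are
\begin{equation}\label{eq:Nonlinear}
d_A\omega_\eta=\ast_\eta b,\qquad G^-=G^+S^{-1}\eta,\qquad
\Delta_\eta u+|du|^2_\eta+2\tr_\eta\bigl(F_A-\tfrac12a\times a\bigr)=12e^u ,
\end{equation}
where $\Delta=\dvg\operatorname{grad}$.

\begin{prop}\label{prop:Einstein}
Let $M$ be closed and let $(\eta,u,b)$ be a smooth solution of \eqref{eq:Nonlinear}. Then the metric $g$ of the triple $\omega'=e^u\omega_\eta$ satisfies $\Ric=-6g$, and the curvature of $\Lambda^+$ is $G$.
\end{prop}

\begin{proof}
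The first equation gives $\ast_g\,d_A\omega'=J\,du-b$. By \eqref{eq:Cross}, $A'=A+a$ is the Levi--Civita connection of $\omega'$. Set $Y=J\cdot a+du$. Then $JY=b-a$, and therefore
\[
F_{A'}+d_{A'}(JY)=G .
\]
Since $\omega'$ is parallel, $d_{A'}(JY)=(\nabla Y^\sharp)\cdot\omega'$. The anti-self-dual part of this form is $\tfrac12(\mathcal L_Yg)_0\cdot\omega'$ and its trace is $\tfrac32\dvg Y$. The second equation says that $G=G^+S^{-1}\omega_\eta$ is self-dual for $g$. By \eqref{eq:Curvature} this means that $\Ric_0=(\mathcal L_Yg)_0$.

For any $E$--valued $1$--form $c$ we have $\sum c_i\wedge\omega_i'=-\ast_g(J\cdot c)$, hence $\tr_g d_{A'}c=-\tfrac12\dvg(J\cdot c)$. Now $F_{A'}=F_A-\tfrac12a\times a+d_{A'}a$ and $J\cdot(3a+JY)=-3\,du$. Using the third equation,
\[
-\tfrac34\Scal+\tfrac32\dvg Y=\tr_g\bigl(3F_{A'}+d_{A'}JY\bigr)=3\tr_g\bigl(F_A-\tfrac12a\times a\bigr)+\tfrac32\Delta_gu=18 .
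\]
We conclude that $\Ric+6g=\mathcal L_Yg$. An expanding Ricci soliton on a closed manifold is Einstein \cite{Ivey}. Integrating the trace shows that $\Ric=-6g$. Then $Y$ is a Killing field, so $Y=0$ by Bochner's theorem, and $F_{A'}=G$.
\end{proof}

The vector field $Y$ plays the role of DeTurck's gauge-fixing term. To separate the linear part of \eqref{eq:Nonlinear}, consider the system
\begin{equation}\label{eq:Linear}
d_A(\eta+f_0)=\ast(b+f_1),\qquad d_A^-b-\Psi\eta=f_2,\qquad d^\ast(du+f_3)+12u=f_4 ,
\end{equation}
where $f_0$ is self-dual and $f_2$ is anti-self-dual. Equations \eqref{eq:Nonlinear} are equivalent to \eqref{eq:Linear} with
\begin{gather*}
f_0=(S-\mathrm{id})\omega,\qquad \ast f_1=(\ast_\eta-\ast)b-Z_1,\qquad \ast f_3=(\ast_\eta-\ast)du,\\
f_2=(G^+S^{-1}-\Psi)\eta-\bigl(Z_2+a\times b-\tfrac12a\times a\bigr)^-,\\
f_4=|du|_\eta^2+2\tr_\eta\bigl(F_A-\tfrac12a\times a\bigr)-12(e^u-u).
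\end{gather*}
Write $x=(\eta,u,b,du,d_Ab)$ and $f=(f_0,\dots,f_4)$. Since $\tr\Psi=6$, these formulas have the form
\begin{equation}\label{eq:Sources}
f=(0,\ast Z_1,-Z_2^-,0,2\tr Z_2)+\mathcal N(x,Z_2).
\end{equation}
Here $\mathcal N$ is a smooth \emph{pointwise} function which vanishes to second order at the origin. Its coefficients depend only on $\omega$ and $\Psi$. In particular $W^-$ appears nowhere.

\section{The Ooguri--Vafa metric}\label{sec:OV}

Fix a small $\eps>0$ and an angle $s\in[0,2\pi]$, and set $L=|\log\eps|$. We write $P\lesssim Q$ if $P\leq CL^CQ$, where $C$ is independent of $\eps$ and $s$.

Take coordinates $\rho>0$, $\phi\in\R/2\pi\Z$, $z\in\R$ and $\tau\in\R/2\pi\eps\Z$, and consider the screw motion
\[
\Phi(\rho,\phi,z,\tau)=(\rho,\ \phi+s,\ z+\eps,\ \tau-\eps\phi).
\]
Let $H>0$, $B>0$ and $\psi$ be functions of $(\rho,z)$ such that $H$, $B$ and $\psi-z$ are $\eps$--periodic in $z$. With $\theta=d\tau+\psi\,d\phi$, the coframe
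\begin{equation}\label{eq:Coframe}
e^0=B^2H^{1/2}d\rho,\qquad e^1=BH^{1/2}\rho\,d\phi,\qquad e^2=BH^{1/2}dz,\qquad e^3=H^{-1/2}\theta
\end{equation}
is $\Phi$--invariant. It defines an orthonormal triple $\omega(H,B,\psi)$ with values in the trivial bundle, whose standard frame we call \emph{polar}. The \emph{Cartesian} frame is obtained by multiplying the combination $\eta_2+i\eta_3$ of the components of every triple by $e^{i\phi}$. Under this change the component $A_1$ of a connection becomes $A_1-d\phi$.

\subsection{A periodic chain of centres}

Put $\zeta=\rho e^{i\phi}$. When $B=1$ the Cartesian components of the triple are
\[
\omega_1=dz\wedge\theta+H\rho\,d\rho\wedge d\phi,\qquad \Omega:=\omega_2+i\omega_3=d\zeta\wedge(H\,dz+i\theta).
\]
This is the Gibbons--Hawking ansatz over $\R^3=\{(z,\zeta)\}$, see \cite[\S3.1]{Foscolo}. The forms are closed if $\psi_\rho=\rho H_z$ and $\psi_z=-\rho H_\rho$. For $\kappa\in\R$ let $h_0=\kappa-\log\rho$. The Ooguri--Vafa solution \cite{Ooguri:Vafa}, \cite[\S3]{Gross:Wilson} is given, in terms of Bessel functions, by
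\begin{align*}
h^\ov&=h_0+2\sum_{m\geq1}(-1)^mK_0(2\pi m\rho/\eps)\cos(2\pi mz/\eps),\\
\psi^\ov&=z+2\rho\sum_{m\geq1}(-1)^mK_1(2\pi m\rho/\eps)\sin(2\pi mz/\eps).
\end{align*}
The function $h^\ov$ is harmonic, with poles $\eps/(2|x-x_m|)$ at the points $x_m$ of the axis where $z=(m+\tfrac12)\eps$. On the segment of the axis through $z=m\eps$ we have $\psi^\ov=m\eps$. So the circle bundle extends over the axis, with one fixed point above each $x_m$, to a smooth manifold $\tilde N$. The triple $\omega^\ov=\omega(h^\ov,1,\psi^\ov)$ is smooth and hyperk\"ahler in the Cartesian frame wherever $h^\ov>0$. The functions $z,\zeta$, the vector field $\partial_\phi$ and the map $\Phi$ are all smooth on $\tilde N$.

We set $N=\tilde N/\langle\Phi\rangle$. The Cartesian frame extends $E$ across the axis. Since $\Phi$ rotates this frame through the angle $s$, on $N$ the bundle $E$ is the sum of a trivial line, which carries the first component, and a flat plane bundle.

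\begin{lemma}\label{lem:Topology}
We have $\chi(N)=1$ and $\pi_1(N)=\Z$, and the intersection form of $N$ is zero. The map $\pi_1(\{\rho=\mathrm{const}\})\to\pi_1(N)$ is onto, and its kernel is generated by the $\phi$--circle and the $\tau$--circle.
\end{lemma}

\begin{proof}
The manifold $\tilde N$ retracts onto the chain of spheres above the axis. It is therefore simply connected, and $\Phi$ shifts the chain by one step. This gives all the claims except the one on the intersection form. Changing $s$ changes $\Phi$ by an isotopy, so we may take $s=0$. Then $\zeta$ is an elliptic fibration with a single nodal fibre, and $H_2(N)$ is generated by the class of a fibre.
\end{proof}

\subsection{A connection}

Let $\bar g$ be a reference metric on $N$, equal to $d\rho^2+\rho^2d\phi^2+dz^2+(d\tau+z\,d\phi)^2$ for $\rho\geq\eps$. We choose it so that, after $\rho,z,\tau$ are divided by $\eps$, the metric $\eps^{-2}\bar g$ on $\tilde N$ is independent of $\eps$ and $s$. We write $P=\tilde O(\eps^m)$ if $|\bar\nabla^kP|_{\bar g}\lesssim\eps^{m-k}$ for every $k$.

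The next lemma inserts the Einstein constant into the Ooguri--Vafa metric to leading order. In the Cartesian frame define $\Psi^\ov=\diag(0,3,3)$ and
\begin{equation}\label{eq:A:ov}
A_1^\ov=0,\qquad A_2^\ov+iA_3^\ov=3\zeta\bigl((h^\ov+1)\,dz+i\theta\bigr)-3(\psi^\ov-z)\,d\zeta .
\end{equation}

\begin{lemma}\label{lem:OV}
The connection $A^\ov$ is smooth on $N$. On $\{\rho\leq2\eps L\}$ the metrics $g_{\omega^\ov}$ and $\bar g$ agree up to a factor $\lesssim1$. In the Cartesian frame on this region, $\omega^\ov=\tilde O(1)$ and $A^\ov=\tilde O(\eps)$, and the errors \eqref{eq:Errors} of $(\omega^\ov,A^\ov,\Psi^\ov)$ satisfy $Z_1=\tilde O(\eps)$ and $Z_2=\tilde O(\eps^2)$.
\end{lemma}

\begin{proof}
Formula \eqref{eq:A:ov} is invariant under $\Phi$ in the polar frame. It can also be written as
\[
A^\ov_2+iA^\ov_3=-3i\,\partial_\phi\lrcorner\,\Omega+3\,d(z\zeta),
\]
so it is smooth on $\tilde N$. Since $\mathcal L_{\partial_\phi}\Omega=i\Omega$, we get $dA^\ov=\Psi^\ov\omega^\ov$. Hence $Z_1=A^\ov\times\omega^\ov$ and $Z_2=\tfrac12A^\ov\times A^\ov$.

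In the rescaled coordinates, $h^\ov$ is a fixed function plus $L$. So $\eps^{-2}\omega^\ov$ and $\eps^{-2}A^\ov$ are affine functions of $L$, with fixed smooth coefficients. This gives the stated bounds for $\rho\leq2\eps$. For $\eps\leq\rho\leq2\eps L$ they follow from the formulas, because the Bessel series decay like $e^{-2\pi\rho/\eps}$. Finally, the volume form of $\omega^\ov$ is bounded below by a fixed multiple of that of $\bar g$, and $g_\omega\otimes\dv$ is a cubic polynomial in $\omega$. The two metrics are therefore comparable.
\end{proof}

\section{An Einstein metric with Heisenberg symmetry}\label{sec:Heisenberg}

Away from the axis, $\omega^\ov$ is exponentially close to $\omega(h_0,1,z)$. This triple is invariant under the Heisenberg group, and it degenerates where $h_0=0$. In this section we find an invariant Einstein metric with the same behaviour at $\rho=0$ which instead becomes complex hyperbolic. Here $\theta=d\tau+z\,d\phi$ and we use the polar frame. We write $O^\ast(\rho^m)$ for a function that is $O(\rho^m)$ up to a power of $|\log\rho|$, and likewise for each of its $\rho\partial_\rho$--derivatives.

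\begin{prop}\label{prop:Model}
There are $\kappa\in\R$ and positive functions $H,B$ of $\rho\in(0,\rho_\infty)$ such that the metric of $\omega(H,B,z)$ satisfies $\Ric=-6g$. Its Levi--Civita connection $A$ has curvature $F_A=\Psi\omega$ with $\Psi=\diag(\mu_1,\mu_2,\mu_3)$, and the following hold.
\begin{enumerate}
\item All the $\mu_i$ are positive.
\item As $\rho\to0$ we have $H=h_0+O^\ast(\rho^2)$, $B=1+O^\ast(\rho^2)$, $\Psi=\diag(0,3,3)+O^\ast(\rho^2)$ and
\[
A_1=\bigl(1+O^\ast(\rho^4)\bigr)d\phi,\qquad A_2=\bigl(3\rho(h_0+1)+O^\ast(\rho^3)\bigr)dz,\qquad A_3=\bigl(3\rho+O^\ast(\rho^3)\bigr)\theta .
\]
\item The arc length $t=\int_0^\rho B^2H^{1/2}d\rho$ takes all values in $(0,\infty)$. There are $\lambda_1,\lambda_2>0$ such that, as $t\to\infty$, the coframe \eqref{eq:Coframe} agrees with
\begin{equation}\label{eq:CH}
dt,\qquad\lambda_1e^t\,d\phi,\qquad\lambda_2e^t\,dz,\qquad2\lambda_1\lambda_2e^{2t}\,\theta
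\end{equation}
up to a relative error $O(e^{-4t})$, with all derivatives. Moreover $\mu_i=2+O(e^{-4t})$.
\end{enumerate}
\end{prop}

The coframe \eqref{eq:CH} defines the complex hyperbolic metric. It has $W^+=0$, so its orientation is opposite to the complex one.

\begin{proof}
\emph{Step 1: the equations.} It is convenient to allow $d\theta=-\nu\,d\phi\wedge dz$ with a parameter $\nu\geq0$. Consider a coframe $e^0=dt$, $e^1=\ell_1d\phi$, $e^2=\ell_2dz$, $e^3=\ell_3\theta$, where the $\ell_i$ depend on $t$, and let $q=\nu\ell_3/(\ell_1\ell_2)$. The solution of $d_A\omega=0$ is $A_i=\alpha_ie^i$, with
\[
\alpha_1=\ell_1'/\ell_1+q/2,\qquad\alpha_2=\ell_2'/\ell_2+q/2,\qquad\alpha_3=\ell_3'/\ell_3-q/2 .
\]
Its curvature has components $\ell_i^{-1}(\ell_i\alpha_i)'\,e^0\wedge e^i+\mu_i\,e^j\wedge e^k$, where
\[
\mu_1=\alpha_2\alpha_3,\qquad\mu_2=\alpha_1\alpha_3,\qquad\mu_3=\alpha_1\alpha_2-q\alpha_3 .
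\]
The Einstein equations are therefore
\begin{equation}\label{eq:ODE:t}
(\ell_i\alpha_i)'=\ell_i\mu_i,\qquad\mu_1+\mu_2+\mu_3=6 .
\end{equation}
The first three of these imply
\begin{equation}\label{eq:ODE:mu}
\mu_i'=\alpha_j(\mu_k-\mu_i)+\alpha_k(\mu_j-\mu_i),\qquad
\alpha_3'=\tfrac32\mu_3-\alpha_3^2-\frac{\mu_1\mu_2}{2\alpha_3^2},
\end{equation}
so the fourth is preserved. As $\alpha_1=\mu_2/\alpha_3$ and $\alpha_2=\mu_1/\alpha_3$, the system \eqref{eq:ODE:mu} is autonomous in $(\mu,\alpha_3)$.

\emph{Step 2: solutions near $\rho=0$.} Let a dot denote $\rho\partial_\rho$ and consider
\begin{equation}\label{eq:ODE:rho}
\dot H=-\nu-2H^2p,\qquad\dot p=6\rho^2B^4+2Hp^2,\qquad\dot B=vB,\qquad\dot v=12\rho^2B^4H .
\end{equation}
Put $h=\kappa-\nu\log\rho$. We look for a solution with $(H-h,\,p,\,\log B,\,v)\to0$ as $\rho\to0$. Integration from $0$ gives a contraction on a short interval, for the norm
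\[
\sup\bigl(\rho^{-7/4}(|p|+|v|)+\rho^{-3/2}(|H-h|+|\log B|)\bigr).
\]
This is locally uniform in $(\kappa,\nu)$, so the solution depends continuously on these parameters. Substituting it back into \eqref{eq:ODE:rho} gives
\begin{equation}\label{eq:Expansion}
\begin{gathered}
p=3\rho^2+O^\ast(\rho^4),\qquad v=3\rho^2(2h+\nu)+O^\ast(\rho^4),\\
B=1+3\rho^2(h+\nu)+O^\ast(\rho^4),\qquad H=h+O^\ast(\rho^2).
\end{gathered}
\end{equation}
The quantity $v(1+v)-6\rho^2B^4H-H^2p^2-\nu p$ is a first integral of \eqref{eq:ODE:rho}. It tends to $0$ as $\rho\to 0$, so it vanishes.

We restrict to the connected set of parameters $\mathcal P=\{\nu>0\}\cup\{(\kappa,\nu)=(1,0)\}$. Then $H>0$ for small $\rho$, and we can form the coframe \eqref{eq:Coframe}. With $y=v-Hp$ and $V=\rho B^2H^{1/2}$ we have $dt=V\,d\rho/\rho$, $Vq=\nu/H$ and $V(\alpha_1,\alpha_2,\alpha_3)=(1+y,\,y,\,Hp)$. Equivalently,
\begin{equation}\label{eq:A:model}
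\ell_1\alpha_1=\frac{1+y}{B},\qquad\ell_2\alpha_2=\frac{y}{\rho B},\qquad\ell_3\alpha_3=\frac{p}{\rho B^2}.
\end{equation}
The first integral says exactly that $\sum\mu_i=6$. It also gives $\dot y=6V^2+\nu p=v+y(v+Hp)$, and differentiating \eqref{eq:A:model} then yields the rest of \eqref{eq:ODE:t}. By \eqref{eq:Expansion}, $y=3\rho^2(h+\nu)+O^\ast(\rho^4)$. Hence $\mu=(0,3,3)+O^\ast(\rho^2)$, and all $\alpha_i$ and $\mu_i$ are positive for small $\rho$. When $\nu=1$ we also obtain the expansions in (ii).

\emph{Step 3: the possible behaviours.} Continue the solution of \eqref{eq:ODE:t} to its maximal interval $(0,t_{\max})$. By analyticity it keeps the form of Step 2, with $\rho=\ell_1/\ell_2$. While the $\alpha_i$ are positive, $m=\min_i\mu_i$ is non-decreasing by \eqref{eq:ODE:mu}. While the $\mu_i$ are positive, the $\ell_i\alpha_i$ increase. So all these functions stay positive, and $\mu_i<6$.

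Let $\mathcal S\subset\mathcal P$ be the open set of parameters for which $\alpha_3<m/5$ at some time. This inequality implies $\alpha_3'<9-\tfrac{25}2$, so it persists and forces $t_{\max}<\infty$.

Outside $\mathcal S$ we have $m^2/25\leq\alpha_3^2\leq\mu_1\mu_2/\mu_3$, the second inequality because $q\geq0$. Thus, after any positive time, the $\alpha_i$ are bounded above and below and $q$ is bounded. It follows that $t_{\max}=\infty$. Since
\[
\frac{d}{dt}\sum_i(\mu_i-2)^2=-2\sum_{\text{cyclic}}\alpha_k(\mu_i-\mu_j)^2,
\]
we have $\mu\to(2,2,2)$. The equation for $\alpha_3$ is then asymptotic to $\alpha_3'=-(\alpha_3^2-1)(\alpha_3^2-2)/\alpha_3^2$, so $\alpha_3$ converges to $1$ or to $\sqrt2$. On the plane $\sum\mu_i=6$, the linearisation of \eqref{eq:ODE:mu} has eigenvalues
\[
-3\sqrt2,\ -3\sqrt2,\ -\sqrt2\quad\text{at }\alpha_3=\sqrt2,\qquad\qquad-4,\ -6,\ 2\quad\text{at }\alpha_3=1 .
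\]
The first point is a sink. So the set $\mathcal R\subset\mathcal P\setminus\mathcal S$ on which $\alpha_3\to\sqrt2$ is open in $\mathcal P$.

\emph{Step 4: shooting.} If $\nu=0$ then $\alpha_3^2=\mu_1\mu_2/\mu_3\geq m^2/6$, and it follows that $(1,0)\in\mathcal R$.

Next take $\nu=1$ and write $\rho=e^\kappa\hat\rho$. Then $h=-\log\hat\rho$, and the two terms of \eqref{eq:ODE:rho} containing $\rho^2$ acquire the factor $e^{2\kappa}$. The contraction of Step 2 is uniform as this factor tends to $0$. So as $\kappa\to-\infty$ the solution $(H-h,p,B,v)$ converges to $(0,0,1,0)$ on $0<\hat\rho\leq2$. For very negative $\kappa$ the function $H$ thus reaches $0$ while $B$ stays bounded. Then $\ell_3=H^{-1/2}$ blows up at a finite value of $t$, and the parameter lies in $\mathcal S$.

The sets $\mathcal R$ and $\mathcal S$ are open, disjoint and non-empty, so some parameter lies in neither. It has $\nu>0$. The symmetry $(\rho,H,p)\mapsto(\nu^{1/2}\rho,H/\nu,\nu p)$ of \eqref{eq:ODE:rho} allows us to take $\nu=1$. The solution converges to the second stationary point, and by the stable manifold theorem it does so at the rate $e^{-4t}$. At that point $\alpha=(2,2,1)$ and $q=2$, so $(\ell_i'/\ell_i)=(1,1,2)$. This proves (iii).
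\end{proof}

From now on $\kappa$ is the constant of Proposition \ref{prop:Model}. We fix $\rho_0>0$ such that $H\geq1$ and $\mu_2,\mu_3\geq2$ for $\rho\leq\rho_0$. We also fix $t_1>t(\rho_0)$ such that all $\mu_i\geq1$ for $t\geq t_1$.

\section{Approximate Einstein metrics}\label{sec:Approximate}

Let $X$ be as in Theorem \ref{thm:Filling}. We normalise its metric by $\Ric=-6g_X$ and give it the orientation \emph{opposite} to the complex one. Then $W^+=0$. On $E=\Lambda^+$ we have the tautological triple and the Levi--Civita connection, and $\Psi=2\,\mathrm{id}$.

\subsection{The $4$--manifold $M_\gamma$}

Each cusp is isometric to $(-\infty,0]\times P$ with the metric
\[
d\hat t^{\,2}+e^{2\hat t}(dx^2+dy^2)+4e^{4\hat t}\vartheta^2,\qquad d\vartheta=-dx\wedge dy ,
\]
where $P$ is a circle bundle over a flat torus $\T$ and $\vartheta$ is a connection form. As the degree is one, the fibres have $\vartheta$--length equal to the area $|\T|$. Given a slope $\gamma$, rotate the coordinates so that $\gamma=(|\gamma|,0)$, and define
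\begin{equation}\label{eq:Parameters}
e^T=\frac{|\gamma|}{2\pi\lambda_1},\qquad\eps=\frac{2\pi\lambda_1|\T|}{\lambda_2|\gamma|^2},\qquad
\phi=\frac{2\pi x}{|\gamma|},\qquad z=\frac{\eps|\gamma|y}{|\T|},\qquad\theta=\frac{2\pi\eps}{|\T|}\vartheta .
\end{equation}
In the coordinates $(\phi,z)$ the lattice of $\T$ is generated by $(2\pi,0)$ and $(s,\eps)$, for some $s\in[0,2\pi]$. Two circle bundles with connection over a torus, with the same non-zero constant curvature, are isomorphic after a translation of the base. So $(P,\theta)$ is identified with a level set of $\rho$ in $N$, equipped with the form $d\tau+z\,d\phi$. If $t=\hat t+T$, then the cusp is the region $t\leq T$ of the metric \eqref{eq:CH}.

We regard $t$ also as the function of $\rho$ on $N$ given by Proposition \ref{prop:Model}. Let $M=M_\gamma$ be the closed manifold obtained by replacing each cusp with the region $\{t\leq T\}$ of $N$. The polar frame glues the bundles $E$ together. The parameters $\eps$ of the different cusps are comparable, because the lengths of the slopes are, and we use the same letter for all of them. Constants may depend on $X$ and $K$. Note that $e^{-2T}$ is comparable to $\eps$.

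\subsection{The approximate solution}

Outside the fillings we keep the data $(\omega,A,\Psi)$ of $X$. In each filling we define them as follows.
\begin{enumerate}
\item For $\rho\leq\eps L$ take $(\omega^\ov,A^\ov,\Psi^\ov)$.
\item For $\rho\geq2\eps L$ and $t\leq T-1$ take the Einstein model of Proposition \ref{prop:Model}.
\item For $\eps L\leq\rho\leq2\eps L$ interpolate between (i) and (ii), using a fixed cut-off function of $\rho/\eps L$. We interpolate $A$, $\Psi$ and the three functions $H,B,\psi$, and we let $\omega=\omega(H,B,\psi)$.
\item For $T-1\leq t\leq T$ interpolate between (ii) and the cusp, using a fixed cut-off function of $t-T$. We interpolate $A$, $\Psi$ and the three functions $\ell_i$.
\end{enumerate}
Then $\omega$ is an orthonormal triple on $M$, and $\Psi$ is symmetric with trace $6$. Let $N_0\subset M$ denote any one of the regions $\{\rho<\rho_0\}$. Define a $1$--Lipschitz function $\delta\geq0$ on $M$ by $\delta=T-\max(t,t_1)$ in the fillings and $\delta=0$ elsewhere. On $N_0$ it is constant and $e^{-2\delta}$ is comparable to $\eps$. By Proposition \ref{prop:Model} and the choice of $\rho_0$ and $t_1$, there is a fixed $c>0$ such that
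\begin{equation}\label{eq:Positivity}
\begin{gathered}
\Psi\geq\diag(0,2,2)\ \text{ on each }N_0,\qquad\Psi\geq c\ \text{ outside the regions }\{\rho<\rho_0/2\},\\
\Psi\geq1\ \text{ where }d\delta\neq0 .
\end{gathered}
\end{equation}
Moreover the components $A_2$ and $A_3$ are uniformly bounded on $N_0$.

\begin{lemma}\label{lem:Geometry}
On $N_0$ the metrics $g_\omega$ and $\bar g$ agree up to a factor $\lesssim1$. Set $r=L^{-C_0}e^{-2\delta}$, with $C_0$ large and fixed. Then around every $p\in M$ there are a chart on the ball of radius $r(p)$ and a frame of $E$ with the following properties. The metric $r(p)^{-2}g_\omega$ is uniformly equivalent to the Euclidean one, and $r(p)^{-2}\omega$, $A$ and $\Psi$ are uniformly bounded in $C^7$.
\end{lemma}

\begin{proof}
For $\eps\leq\rho\leq\rho_0$ we have $1\leq H\leq CL$, and $B^{\pm1}$ is bounded. With Lemma \ref{lem:OV} this gives the first claim. It also shows that $\omega$, $A$ and $\Psi$ are $\tilde O(1)$ on $N_0$ in the Cartesian frame. The metric $\eps^{-2}\bar g$ has bounded geometry, uniformly in $s$. The second claim follows on $N_0$ after shrinking the radius by a power of $L$ and making a linear change of coordinates.

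In the rest of a filling, the structure functions of the coframe and the components of $A$ and $\Psi$ are bounded, with all derivatives. The metric is uniformly equivalent to the cusp metric, whose injectivity radius is at least a fixed multiple of $e^{-2\delta}$. The remainder of $M$ is a fixed compact manifold.
\end{proof}

\subsubsection{The error}

The tensors $Z_1$ and $Z_2$ of \eqref{eq:Errors} are supported in the regions (i), (iii) and (iv). In region (iii) the Bessel series are $\tilde O(\eps^6)$. Comparing \eqref{eq:A:ov} with Proposition \ref{prop:Model}.(ii), we find there
\[
\omega-\omega^\ov=\tilde O(\eps^2),\qquad A-A^\ov=\tilde O(\eps^3),\qquad\Psi-\Psi^\ov=\tilde O(\eps^2).
\]
In region (iv) the data differ from those of the cusp by $O(e^{-4T})=O(\eps^2)$. Together with Lemma \ref{lem:OV} this gives
\begin{equation}\label{eq:Error}
\begin{aligned}
&Z_1=\tilde O(\eps),\quad Z_2=\tilde O(\eps^2)&&\text{on }\{\rho\leq2\eps L\},\text{ a set of volume}\lesssim\eps^4,\\
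&|\nabla^kZ_1|+|\nabla^kZ_2|\leq C_k\eps^2&&\text{on }\{T-1\leq t\leq T\}.
\end{aligned}
\end{equation}
In particular $|F_A|$ is uniformly bounded, and so is $r^k|\nabla^kF_A|$ for $k\leq5$.

\section{Perturbation to Einstein metrics}\label{sec:Perturbation}

\subsection{Weighted Sobolev spaces}

Let $w=e^{\delta/2}$. For a form $x$ with values in $\R$ or $E$, and for $k\leq 5$, set
\[
\|x\|_k^2=\sum_{j=0}^k\int_Mw^2r^{2j}|\nabla^jx|^2\dv ,\qquad\|x\|=\|x\|_0 .
\]
Since $w\leq C\eps^{-1/4}$, and $w$ is bounded in region (iv), the estimates \eqref{eq:Error} give
\begin{equation}\label{eq:Error:norm}
\|Z_1\|_5+\|Z_2\|_5\lesssim\eps^2 .
\end{equation}

Cover $M$ by the charts of Lemma \ref{lem:Geometry}, with bounded overlaps and so that the concentric balls of half the radius still cover. The functions $w$ and $r$ vary by bounded factors on each chart. Hence $\|x\|_k^2$ is uniformly equivalent to the sum over the charts of $w^2r^4\|x\|^2_{H^k}$. Here the local norm is that of the components of $x$ in orthonormal frames, on the ball rescaled to unit size. Now $w^{-1}r^{-2}=L^{2C_0}e^{7\delta/2}\lesssim\eps^{-7/4}$. So in every chart
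\begin{equation}\label{eq:Sobolev}
\|x\|_{C^{2,1/2}}\leq C\|x\|_{H^5}\lesssim\eps^{-7/4}\|x\|_5 .
\end{equation}
The space $H^5$ of a $4$--ball is an algebra, and it is stable under composition with smooth functions. Therefore the map $\mathcal N$ of \eqref{eq:Sources} satisfies
\begin{equation}\label{eq:Quadratic}
\|\mathcal N(\mathbf x)-\mathcal N(\mathbf y)\|_5\lesssim\eps^{-7/4}\bigl(\|\mathbf x\|_5+\|\mathbf y\|_5\bigr)\|\mathbf x-\mathbf y\|_5
\end{equation}
whenever $\|\mathbf x\|_5,\|\mathbf y\|_5\leq2\eps^{15/8}$. Here $\mathbf x$ and $\mathbf y$ stand for the full argument of $\mathcal N$.

\subsection{The linear estimate}

By \eqref{eq:Positivity}, $\Psi$ controls every component of $\eta$ except the first one near the axis. The next lemma deals with that component. It is where the vanishing of the intersection form of $N$ enters.

\begin{lemma}\label{lem:Poincare}
Every compactly supported $2$--form $\sigma$ on $N_0$ satisfies $\|\sigma\|_{L^2}\lesssim\|d\sigma\|_{L^2}+\|\sigma^+\|_{L^2}$.
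\end{lemma}

\begin{proof}
We first find a compactly supported $\beta$ with $d\beta=d\sigma$ and $\|\beta\|_{L^2}\lesssim\|d\sigma\|_{L^2}$. By Lemma \ref{lem:Geometry} we may use the metric $\bar g$ for this.

On $\{\rho\geq\eps\}$ put $\beta'=-\int_\rho^{\rho_0}\partial_\rho\lrcorner\,d\sigma$, so that $d\beta'=d\sigma$ there. Expand $\beta'$ in the coframe $d\phi$, $dz$, $d\tau+z\,d\phi$. Along a ray, each component enters the $L^2$--norm with the weight $\rho$ or $\rho^{-1}$. The corresponding component of $\partial_\rho\lrcorner\,d\sigma$ has the same weight. The Cauchy--Schwarz inequality gives
\[
\|\beta'\|_{L^2}^2\leq\int_\eps^{\rho_0}\rho\,d\rho\int_\eps^{\rho_0}\frac{d\rho}\rho\ \|d\sigma\|^2_{L^2}\leq CL\|d\sigma\|_{L^2}^2 .
\]
Let $\chi$ be a fixed function of $\rho/\eps$, equal to $0$ for $\rho\leq\eps$ and to $1$ for $\rho\geq2\eps$. The form $d(\sigma-\chi\beta')$ is supported in $\{\rho\leq2\eps\}$, and its norm is $\lesssim\eps^{-1}\|d\sigma\|_{L^2}$. It is trivial in $H^3_c(N_0)\cong H^3_c(\{\rho<3\eps\})$. After rescaling by $\eps$, the regions $\{\rho\leq3\eps\}$ form a compact family parametrised by $s$. Hodge theory with relative boundary conditions gives a primitive $\beta''$ on this region with
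\[
\|\beta''\|_{L^2}\leq C\eps\|d(\sigma-\chi\beta')\|_{L^2}\lesssim\|d\sigma\|_{L^2}.
\]
Extend $\beta''$ by zero and set $\beta=\chi\beta'+\beta''$. Then $d\beta=d\sigma$ weakly.

Now $\sigma-\beta$ is closed and compactly supported. By Lemma \ref{lem:Topology}, $\int(\sigma-\beta)\wedge(\sigma-\beta)=0$. So its self-dual and anti-self-dual parts with respect to $g_\omega$ have the same norm, and $\|\sigma^-\|_{L^2}\leq\|\sigma^+\|_{L^2}+2\|\beta\|_{L^2}$.
\end{proof}

\begin{prop}\label{prop:Linear}
Let $\eps$ be small. For every $f$ with $\|f\|_5<\infty$ the system \eqref{eq:Linear} has a unique solution, and $x=(\eta,u,b,du,d_Ab)$ satisfies $\|x\|_5\lesssim\|f\|_5$.
\end{prop}

\begin{proof}
We first prove the estimate for smooth solutions. The first equation says that $b+f_1=d_A^\ast(f_0-\eta)$. Pair it with $w^2b$, integrate by parts and use the second equation. Since $d(w^2)=w^2d\delta$, we obtain
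\[
\mathcal E:=\int w^2\bigl(|b|^2+\langle\Psi\eta,\eta\rangle\bigr)\leq\int w^2|d\delta|\,|\eta|\,|b|+C\|f\|\bigl(\|\eta\|+\|b\|+\|d_Ab\|\bigr).
\]
By \eqref{eq:Positivity}, $\Psi\geq0$ everywhere and the integral on the right is at most $\tfrac12\mathcal E$.

For any $E$--valued $1$--form $c$, Stokes' Theorem gives
\[
\Bigl|\int|d_A^+c|^2-|d_A^-c|^2\Bigr|\leq C\int|F_A|\,|c|^2 .
\]
Take $c=wb$. As $F_A$ and $\Psi$ are bounded and $d_A^-b=\Psi\eta+f_2$, we get
\begin{equation}\label{eq:Energy}
\|d_Ab\|\leq C\bigl(\|\eta\|+\|b\|+\|f\|\bigr),\qquad\mathcal E\leq C\|f\|\bigl(\|\eta\|+\|b\|+\|f\|\bigr).
\end{equation}

Let $\chi$ be a fixed cut-off function on $N_0$, equal to $1$ for $\rho\leq\rho_0/2$. We apply Lemma \ref{lem:Poincare} to $\sigma=\chi(\eta+f_0)_1$. Its self-dual part is $\chi(f_0)_1$, and
\[
d\sigma=d\chi\wedge(\eta+f_0)_1+\chi\bigl(\ast(b+f_1)-A\times(\eta+f_0)\bigr)_1 .
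\]
The first component of $A\times\eta$ involves only $A_2,A_3,\eta_2,\eta_3$. By \eqref{eq:Positivity}, $\mathcal E$ controls $\eta_2$ and $\eta_3$ on $N_0$, and it controls all of $\eta$ outside the regions $\{\rho<\rho_0/2\}$. Since $w$ is constant on $N_0$, we conclude that $\|\eta\|^2\lesssim\mathcal E+\|f\|^2$. Combined with \eqref{eq:Energy}, this yields $\|\eta\|+\|b\|+\|d_Ab\|\lesssim\|f\|$.

Pairing the third equation with $w^2u$ gives
\[
\|du\|^2+12\|u\|^2\leq\|u\|\,\|du\|+C\|f\|\bigl(\|u\|+\|du\|\bigr).
\]
Thus $\|x\|\lesssim\|f\|$.

For the higher derivatives we use the following consequences of \eqref{eq:Linear}:
\begin{gather*}
d_A\eta=\ast(b+f_1)-d_Af_0,\qquad d_A(d_A^+b)=F_A\times b-d_A(\Psi\eta+f_2),\\
d_A\ast b=F_A\times(\eta+f_0)-d_A\ast f_1,\qquad d^\ast du=f_4-12u-d^\ast f_3 .
\end{gather*}
The operators $d$ on $\Lambda^\pm$ and $d\oplus d^\ast$ on $\Lambda^1$ have injective symbols. Apply their interior estimates in the charts, successively to $\eta$, $d_A^+b$, $b$ and $du$. After rescaling, the terms without derivatives on the right-hand sides are multiplied by $r\leq1$. Summing over the charts gives $\|x\|_{k+1}\leq C(\|x\|_k+\|f\|_{k+1})$ for $k\leq4$. The estimate follows.

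Eliminating $b$ reduces \eqref{eq:Linear} to equations for the self-adjoint elliptic operators $d_A^-d_A^\ast+\Psi$ and $d^\ast d+12$. They are injective by the estimate, hence invertible. This gives existence and uniqueness for smooth $f$, and the general case follows by density.
\end{proof}

\subsection{The non-linear problem}

We can now prove Theorem \ref{thm:Filling}, in the following more precise form.

\begin{theorem}\label{thm:Filling:precise}
Let $X$ and $K$ be as in Theorem \ref{thm:Filling}. If the slopes are long enough, then $M_\gamma$ has a metric $g_\gamma$ with $\Ric=-6g_\gamma$ and $|g_\gamma-g_\omega|\leq\eps^{1/5}$. As the lengths of the slopes tend to infinity:
\begin{enumerate}
\item $(M_\gamma,g_\gamma)$, based at a fixed point outside the fillings, converges to $(X,g_X)$, and the volumes converge;
\item $(M_\gamma,L\eps^{-2}g_\gamma)$, based at the fixed point of the circle action in any of the fillings, converges to the Taub--NUT metric on $\R^4$;
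\item the self-dual block $W^++\tfrac1{12}\Scal$ of the curvature operator of $g_\gamma$ differs from $-\Psi$ by a uniformly small amount. In particular $W^+\not\equiv0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Consider the Banach space of triples $(\eta,u,b)$ with norm $\|x\|_5$. Send $x$ to the solution of \eqref{eq:Linear} with $f$ given by \eqref{eq:Sources}. By Proposition \ref{prop:Linear}, \eqref{eq:Error:norm} and \eqref{eq:Quadratic}, the image of $0$ has norm $\lesssim\eps^2$, and on the ball of radius $\eps^{15/8}$ the map has Lipschitz constant $\lesssim\eps^{1/8}$. For small $\eps$ it is a contraction of this ball. Its fixed point solves \eqref{eq:Nonlinear} and satisfies $\|x\|_5\lesssim\eps^2$. By \eqref{eq:Sobolev}, $|x|\lesssim\eps^{1/4}$ and $(\eta,u)$ is of class $C^{2,1/2}$.

After $b$ is eliminated, \eqref{eq:Nonlinear} is a quasi-linear second order system for $(\eta,u)$. It is elliptic because $\eta$ is small, so the solution is smooth. Proposition \ref{prop:Einstein} provides the Einstein metric $g_\gamma$. It also identifies the curvature of $\Lambda^+$ with $G$, and $|G-\Psi\omega|\lesssim\eps^{1/4}$. This proves (iii).

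For (i) and (ii) it is enough to consider $g_\omega$. The region $\{\delta\geq D\}$ has volume $O(e^{-4D})$, so (i) follows from Proposition \ref{prop:Model}.(iii). Near a pole we have $h^\ov=L+\eps/(2|x-x_m|)+O(1)$. In the coordinates $y=L(x-x_m)/\eps$, the metric $L\eps^{-2}g_\omega$ therefore converges to the Gibbons--Hawking metric of $1+1/(2|y|)$, which is the Taub--NUT metric.
\end{proof}

\begin{remark*}
A cusp of degree $d>1$ would need $d$ centres in each period. The intersection form of the filling then has rank $d-1$, and Lemma \ref{lem:Poincare} fails. The corresponding modes move the centres along the axis. We do not study that case. We note also that $\det\Psi$ vanishes along the axis. This is the condition found by Biquard \cite{Biquard} for hyperk\"ahler bubbles to form in Einstein $4$--manifolds.
\end{remark*}

\section{Definite Einstein $4$--manifolds}\label{sec:Definite}

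Let $\xi=e^{i\pi/3}$ and $\mathcal O=\Z[\xi]$. In the abelian surface $\C^2/\mathcal O^2$ consider the four elliptic curves through the origin with directions
\[
v_1=(1,0),\qquad v_2=(0,1),\qquad v_3=(1,1),\qquad v_4=(1,\xi).
\]
Since $\xi$ and $1-\xi$ are units, any two of them meet only at the origin. Let $\overline X$ be the blow-up at the origin. The proper transforms $D_1,\dots,D_4$ are disjoint and have self-intersection $-1$. Hirzebruch \cite{Hirzebruch} discovered that $X=\overline X\setminus\bigcup D_j$ is a complex hyperbolic surface of finite volume, with toroidal compactification $\overline X$; see also \cite{DiCerbo:Stover}. Its cusps are punctured tubular neighbourhoods of the $D_j$, so they have degree one. The slopes at the $j$th cusp are the primitive elements of $H_1(D_j)=\mathcal Ov_j\subset\mathcal O^2$.

\begin{lemma}\label{lem:Fillings}
For any slopes, $\chi(M_\gamma)=5$ and $\pi_1(M_\gamma)=\mathcal O^2/\langle\gamma_1,\dots,\gamma_4\rangle$. With the complex orientation of $X$, the signature of $M_\gamma$ is $3$. Moreover $M_\gamma$ contains an embedded sphere of odd self-intersection.
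\end{lemma}

\begin{proof}
We have $\chi(\overline X)=1$ and $\sign(\overline X)=-1$. Each of the four disc bundles removed has Euler characteristic $0$ and signature $-1$. By Lemma \ref{lem:Topology}, each copy of $N$ has Euler characteristic $1$ and signature $0$. Additivity gives the two numbers.

By Lemma \ref{lem:Topology} and van Kampen's Theorem, $\pi_1(M_\gamma)$ is obtained from $\pi_1(X)$ by killing the circle fibres and lifts of the slopes. The fibres are the meridians of the $D_j$. Killing them gives $\pi_1(\overline X)=\mathcal O^2$.

The exceptional curve has self-intersection $-1$ and meets the boundary of each cusp in a fibre. In $N$ a fibre bounds a disc, the preimage of an arc ending at the pole. The discs of two nearby fibres meet once, transversally. Capping off the four boundary circles gives a sphere whose self-intersection is $-1+4$ modulo $2$.
\end{proof}

\begin{theorem}\label{thm:Definite}
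For every $n\geq1$ there are infinitely many pairwise non-homothetic Einstein manifolds of negative scalar curvature homeomorphic to
\[
\#_{4n-1}\CP\ \#_{n-1}\overline{\CP}.
\]
For $n=1$ they have holonomy $SO(4)$. When normalised by $\Ric=-6g$, their volumes are less than $n\pi^2/6$ and converge to this value.
\end{theorem}

\begin{proof}
For a large integer $m$ take
\[
\gamma_1=(m+\xi)v_1,\qquad\gamma_2=(m+1+\xi)v_2,\qquad\gamma_3=(m+\xi)v_3,\qquad\gamma_4=(m+n+\xi)v_4 .
\]
These classes are primitive, and their lengths are all comparable to $m$. The elements $m+\xi$ and $m+1+\xi$ form a basis of $\mathcal O$. So $\gamma_1,\gamma_2,\gamma_3$ span $\Z(m+\xi)\oplus\mathcal O$. The quotient of $\mathcal O^2$ by this subgroup is infinite cyclic, generated by $(1,0)$, and $\gamma_4$ maps to $n$ times the generator. Hence $\pi_1(M_\gamma)=\Z/n\Z$.

By Theorem \ref{thm:Filling:precise}, $M_\gamma$ is Einstein for all large $m$. Its universal cover has Euler characteristic $5n$, signature $3n$ and odd intersection form. Thus $b_2^+=4n-1$ and $b_2^-=n-1$. An odd unimodular form which is indefinite, or of rank $3$, is diagonalisable. The homeomorphism type now follows from Freedman's Theorem \cite{Freedman}.

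Return to the orientation of Section \ref{sec:Approximate}, in which $\sign(M_\gamma)=-3$. The Gauss--Bonnet and signature formulas give
\[
1=2\chi(M_\gamma)+3\sign(M_\gamma)=\frac1{4\pi^2}\int_{M_\gamma}\bigl(2|W^+|^2+24\bigr)\dv .
\]
Since $W^+\not\equiv0$, the volume of $M_\gamma$ is less than $\pi^2/6$. As $m\to\infty$ it converges to the volume of $X$, which is $\pi^2/6$ because $\chi(X)=1$. So the volume takes infinitely many values, and infinitely many of the metrics are pairwise non-homothetic.

Finally let $n=1$. A closed simply connected $4$--manifold of negative Ricci curvature is neither a Riemannian product nor locally symmetric. By Berger's classification its holonomy is $U(2)$ or $SO(4)$. In one orientation $b_2^+(M_\gamma)=0$, and in the other the Miyaoka--Yau inequality $\chi\geq3\sign$ fails. Hence $g_\gamma$ is not K\"ahler.
\end{proof}

The case $n=1$ is Theorem \ref{thm:Main}.

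\end{document}
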